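\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}
\newtheorem{question}{Question}
\newtheorem{definition}{Definition}

\def\RR{\mathbb{R}}
\def\SSS{\mathbb{S}}
\def\calT{\mathcal{T}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\paren}[1]{\left(#1\right)}

\title{Sharp Rate for the H\"older Exponent of\\ Linear and Nonlinear Conductivity Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the equation $\dv(\sigma|\nabla u|^{p-2}\nabla u)=0$ in $\RR^n$, where $\sigma$ is a measurable scalar function with $1\le\sigma\le K$. For every $1<p<n$ we show that the optimal H\"older exponent of its solutions is $\exp(-(\Gamma+o(1))K^{1/p})$ as $K\to\infty$, where $\Gamma=\pi(n-p)(p-1)^{1-2/p}/(2p^2)$. For $p=2$ the rate is $\pi(n-2)\sqrt K/8$. This settles, to leading exponential order, the higher dimensional case of the isotropic problem that Piccinini and Spagnolo solved in the plane. The rate is attained by two materials arranged in spiral layers. We also show that the same rate governs the slowest growth of a nonconstant entire solution.
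\end{abstract}

\section{Introduction}

The potential in a locally isotropic conductor is H\"older continuous, however irregularly the materials are mixed. The exponent deteriorates as the contrast between the materials grows. For linear materials in the plane the exact dependence has been known since 1972, but the planar argument does not extend to higher dimensions.

Fix $n\ge2$ and $1<p<n$. A \emph{conductivity} is a measurable function $\sigma$ with values in $[1,K]$. A \emph{solution} is a function $u\in W^{1,p}_{\mathrm{loc}}$ that satisfies
\begin{equation}\label{eq:pde}
\dv\paren{\sigma|\nabla u|^{p-2}\nabla u}=0
\end{equation}
weakly, for some conductivity $\sigma$. Let $\alpha_{n,p}(K)$ be the supremum of all $\alpha$ such that every solution is locally $\alpha$-H\"older.

\begin{question}
How fast does $\alpha_{n,p}(K)$ tend to zero as $K\to\infty$?
\end{question}

We determine the exponential rate together with its constant. Write $B_r$ for the ball of radius $r$ about the origin, and set
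\begin{equation*}
\Gamma\triangleq\frac{\pi\,(n-p)\,(p-1)^{1-2/p}}{2p^2}.
\end{equation*}

\begin{theorem}\label{thm:main}
There is a constant $C=C(n,p)$ such that the following holds for $K\ge C$. Put
\begin{equation*}
\alpha_-=\exp\paren{-\Gamma K^{1/p}-CK^{1/(2p)}\log K}\quad\text{and}\quad \alpha_+=K^C\exp\paren{-\Gamma K^{1/p}}.
\end{equation*}
\begin{itemize}
\item[-] Every solution in $B_R$ satisfies $\osc_{B_r}u\le2(r/R)^{\alpha_-}\osc_{B_R}u$ for $0<r\le R$.
\item[-] Some conductivity taking only the values $1$ and $K$ has a bounded solution in $B_1$ that is not $\alpha_+$-H\"older at the origin.
\end{itemize}
\end{theorem}

Thus $\alpha_-\le\alpha_{n,p}(K)\le\alpha_+$. For the linear conductivity equation in dimension $n\geq3$, this reads
\begin{equation*}
\log\frac1{\alpha_{n,2}(K)}=\frac{\pi(n-2)}{8}\sqrt K+O\paren{K^{1/4}\log K}.
\end{equation*}
We do not determine the lower order term. Section~\ref{sec:entire} treats solutions defined on all of $\RR^n$.

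\begin{theorem}[Informal]
The Liouville theorem for \eqref{eq:pde} holds up to growth $|x|^{\alpha_-}$ and fails at growth $|x|^{\alpha_+}$.
\end{theorem}

Theorem~\ref{thm:entire} gives the exact formulation.

\subsection{Related Work}

That $\alpha_{n,p}(K)>0$ is the theorem of De Giorgi and Nash \cite{degiorgi,nash} for $p=2$. For general $p$ see Serrin \cite{serrin} and the monograph \cite{hkm}. If $p>n$, Morrey's embedding gives the exponent $1-n/p$ for every $K$, so the exponent does not degenerate in that range.

\paragraph{The planar problem.}
Piccinini and Spagnolo \cite{ps} solved two extremal problems for $n=p=2$. For symmetric matrix coefficients with eigenvalues in $[1,K]$, the best exponent is $K^{-1/2}$. For scalar coefficients it is the larger number $\frac4\pi\arctan K^{-1/2}$. Their proofs bound the decay of the energy on balls by Wirtinger inequalities on circles. For $p<n$, a small gain in the decay of the energy does not imply continuity. Theorem~\ref{thm:main} is the large contrast counterpart of their scalar theorem in this range.

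\paragraph{Bounds in higher dimensions.}
For $p=2$, the Harnack inequality of Bombieri and Giusti \cite{bg} gives the exponent $\exp(-C\sqrt K)$ with an unspecified constant $C=C(n)$. It applies equally to matrix coefficients. No estimate of that generality can give Theorem~\ref{thm:main}, because the theorem is false for matrices; see Remark~\ref{rmk:matrix}. We make no claim of priority about matrix coefficients, or about the qualitative fact that the exponent can be exponentially small. Our contribution is the exact rate for scalar coefficients, which we have not seen for any $p<n$.

\paragraph{Laminates.}
Marino and Spagnolo \cite{ms} showed that scalar equations can approximate anisotropic ones. The formulas for layered media and the method of oscillating test functions that we use belong to homogenization theory; see Murat and Tartar \cite{mt} and Milton \cite{milton}. Faraco \cite{faraco} used laminates to build planar isotropic examples that are extremal for the integrability of the gradient.

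\paragraph{Radial test functions.}
Testing the equation with a negative power of the solution is due to Moser \cite{moser}. In Proposition~\ref{prop:slope} we combine this with an exponential radial weight, in the manner of Brooks' comparison between volume growth and the spectrum \cite{brooks}. The weight is chosen separately for each level of the solution. Cutoffs that vary only on well chosen spheres, as in Lemma~\ref{lem:thick}, were used by Bella and Sch\"affner \cite{bs}.

\section{Reduction}

Throughout, $c$, $C$ and the implicit constants depend only on $n$ and $p$, and $K$ is large in terms of $n$ and $p$. We put
\begin{equation*}
m\triangleq n-p,\qquad s\triangleq\frac{(p-1)^{1-2/p}}{p}K^{1/p},\qquad\text{so that}\qquad\Gamma K^{1/p}=\frac{\pi ms}{2p}.
\end{equation*}
We also fix three auxiliary parameters,
\begin{equation*}
\varepsilon\triangleq K^{-1/(2p)}\log K,\qquad v\triangleq K^{-2n-3},\qquad T\triangleq\lceil K\rceil.
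\end{equation*}
We write $t=\log|x|$. The uniform probability measure on the unit sphere $\SSS$ is $\mu$, and the spherical gradient is $\nabla_{\SSS}$. The half ball $B_1\cap\{x_n>0\}$ is denoted by $B^+$.

We use the following standard facts \cite{serrin,hkm}. Solutions satisfy interior H\"older estimates, and nonnegative solutions satisfy Harnack's inequality, with constants depending only on $n,p,K$. The Dirichlet problem is solvable in $W^{1,p}$ and obeys the comparison principle. A locally uniform limit of solutions with a fixed conductivity is a solution. Finally, a nonnegative subsolution $g$ satisfies
\begin{equation}\label{eq:moser}
\int\phi^p|\nabla g|^p\le CK\int g^p|\nabla\phi|^p
\qquad\text{and}\qquad
\sup_{B_{1/2}}g^p\le CK^{n/p}\int_{B_1}g^p,
\end{equation}
where $\phi\geq 0$ is a compactly supported Lipschitz function. The power of $K$ in the second bound comes from Moser's iteration. Its $i$th step costs a factor $K^{1/q_i}$ in the norm, where $q_i=p(n/m)^i$, and $\sum_{i\ge0}1/q_i=n/p^2$.

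Both halves of Theorem~\ref{thm:main} reduce to a statement about a single change of scale.

\begin{lemma}\label{lem:reduction}
\begin{enumerate}
\item Let $0<\delta<1/2$. Suppose that every solution in $B_{e^{T+2}}$ with $0\le u\le1$ has $\osc_{B_{1/2}}u\le1-\delta$. Then every solution in $B_R$ satisfies $\osc_{B_r}u\le2(r/R)^{\delta/(T+3)}\osc_{B_R}u$.
\item Let $\sigma$ be a conductivity on $\RR^n$ that is even in $x_n$ and satisfies $\sigma(x/e)=\sigma(x)$. Let $z\in W^{1,p}(B^+)\cap C(\overline{B^+})$ be nonnegative and vanish on $\{x_n=0\}$. Let $u$ be the solution in $B^+$ with boundary values $z$. Suppose that $\gamma>0$ and $u(x/e)\ge e^{-\gamma}z(x)$ whenever $|x|=1$ and $x_n>0$. Then the odd extension of $u$ is a bounded solution in $B_1$, and
\begin{equation}\label{eq:step}
|u(x/e)|\ge e^{-\gamma}|u(x)|\quad\text{for all }x\in B_1.
\end{equation}
\end{enumerate}
\end{lemma}

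\begin{proof}
The class of solutions is preserved by dilations of $x$ and affine changes of $u$. In the first part we may therefore apply the hypothesis $N=\lfloor\log(R/r)/(T+3)\rfloor$ times. This gives the factor $(1-\delta)^N\le e^\delta(r/R)^{\delta/(T+3)}$.

In the second part, $u(x/e)$ and $e^{-\gamma}u(x)$ solve the same equation in $B^+$, and their boundary values are ordered. The comparison principle gives $u(x/e)\ge e^{-\gamma}u(x)\ge0$ in $B^+$, and it also bounds $u$ by $\max z$. To check the equation for the odd extension, split a test function into its even and odd parts. The even part contributes zero by symmetry. The odd part is an admissible test function in each half ball.
\end{proof}

\section{Symmetrization}

In this section we measure how steep a function on the sphere is near a given level. We then compare it with its symmetric rearrangement to show that a function with a long range of values must be steep. The equation plays no role here.

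Let $k(y)\triangleq\frac\varepsilon2e^{-\varepsilon|y|}$. This is a probability density with $k\le1$ and $|k'|\le\varepsilon k$.

\begin{definition}[Slope]
The \emph{slope} of $w\in W^{1,1}(\SSS)$ at the level $\ell\in\RR$ is
\begin{equation*}
S_\ell(w)\triangleq\frac{\int k(w-\ell)\,|\nabla_{\SSS}w|\,d\mu}{v^2+\int k(w-\ell)\,d\mu}.
\end{equation*}
\end{definition}

Let $U(\theta)$ be the measure of a spherical cap of angular radius $\theta$, so that $U'(\theta)$ is a constant multiple of $\sin^{n-2}\theta$. Define the nondecreasing, right continuous function $\theta_w$ by
\begin{equation*}
U(\theta_w(y))=\mu(w\le y).
\end{equation*}
The isoperimetric inequality on the sphere says that a set of measure $U(\theta)$ has normalized perimeter at least $U'(\theta)$; see \cite{bz}. By the coarea formula,
\begin{equation}\label{eq:coarea}
\int k(w-\ell)\,|\nabla_{\SSS}w|\,d\mu\ge\int_\RR k(y-\ell)\,U'(\theta_w(y))\,dy.
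\end{equation}

\begin{lemma}[Symmetrization]\label{lem:sym}
Let $w\in W^{1,1}(\SSS)$, and let $[a,b]$ be an interval of length $L\le K$. Suppose that $\mu(w\le a)\ge v$ and $\mu(w\le b)\le1-v$. Then
\begin{equation*}
\int_a^bS_\ell(w)\,d\ell\ge\frac{L\,(L-C\varepsilon^{-1}\log^2K)}{\theta_w(b)+1/K}.
\end{equation*}
\end{lemma}

\begin{proof}
Write $\theta(\cdot)=\theta_w(\cdot)$. Define $D$ by $e^{-\varepsilon D}=v^2$, so that $D\le C\varepsilon^{-1}\log K$. We may assume $L>2D$, since otherwise the right side is negative.

For $\theta\le\pi/2$ we have $U(\theta)\le2U'(\theta)$. By symmetry, $U'\ge v/2$ on $[\theta(a),\theta(b)]$. As $U'$ is unimodal, the total variation of $\log U'$ on this interval is at most $C\log K$.

Let $I=[a+D,b-D]$. For $\ell\in I$, let $i_-(\ell)$ and $i_+(\ell)$ be the minimum and maximum of $U'$ on $[\theta(\ell-D),\theta(\ell+D)]$, and put $\Delta=\log(i_+/i_-)$. Let $V(y)$ be the variation of $\log U'$ on $[\theta(a),\theta(y)]$. Then $\Delta(\ell)\le V(\ell+D)-V(\ell-D)$, and hence
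\begin{equation*}
\int_I\Delta(\ell)\,d\ell\le2DV(b)\le CD\log K.
\end{equation*}

By \eqref{eq:coarea}, the numerator of $S_\ell(w)$ is at least $(1-v^2)i_-(\ell)$. To bound the denominator, set
\begin{equation*}
\rho(\ell)\triangleq\int_{(a,b]}k(y-\ell)\,d\theta(y),\qquad\text{so that}\qquad\int_\RR\rho\le\theta(b).
\end{equation*}
On $(\ell-D,\ell+D]$, the distribution of $w$ is dominated by the Stieltjes measure $i_+(\ell)\,d\theta$. Outside this interval $k(\cdot-\ell)\le v^2$. The denominator is therefore at most $i_+\rho+2v^2\le i_+(\rho+4v)$. This shows that
\begin{equation*}
S_\ell(w)\ge(1-v^2)\frac{e^{-\Delta(\ell)}}{\rho(\ell)+4v}\quad\text{for }\ell\in I.
\end{equation*}
The Cauchy--Schwarz inequality and the bound $e^{-\Delta/2}\ge1-\Delta/2$ now give
\begin{equation*}
\int_IS_\ell(w)\,d\ell\ge(1-v^2)\frac{\paren{\int_Ie^{-\Delta/2}}^2}{\theta(b)+4vL}\ge(1-v^2)\frac{(L-CD\log K)_+^2}{\theta(b)+1/K}.
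\end{equation*}
The lemma follows from $(L-x)_+^2\ge L(L-2x)$ and $v^2L\le1$.
\end{proof}

\section{Main Technical Tools}

We now state one proposition for each half of Theorem~\ref{thm:main}. The first says that the logarithm of a positive solution cannot be too steep on a typical sphere. For a function $w$ on a ball, let $w^t$ denote the function $\omega\mapsto w(e^t\omega)$ on $\SSS$.

\begin{prop}\label{prop:slope}
Let $f$ be a positive solution in $B_{e^{T+2}}$, and let $w=\log f$. Then, for every $\ell\in\RR$,
\begin{equation*}
\frac1T\int_0^TS_\ell(w^t)\,dt\le(1+C\varepsilon)\frac{ms}{p}.
\end{equation*}
\end{prop}

The second proposition provides a barrier for a layered medium. Let $\theta=\arccos(|x_n|/|x|)\in[0,\pi/2]$ be the angle between $x$ and the vertical axis. For an integer $j\ge1$, define
\begin{equation}\label{eq:layers}
\xi\triangleq t+s\theta,\qquad
\sigma_j\triangleq\begin{cases}K&\text{if the fractional part of }j\xi\text{ is less than }1/p,\\1&\text{otherwise.}\end{cases}
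\end{equation}
The layers are surfaces of revolution of logarithmic spirals, and they bend slowly toward the axis as $|x|$ increases. Each $\sigma_j$ is even in $x_n$ and satisfies $\sigma_j(x/e)=\sigma_j(x)$.

\begin{prop}\label{prop:barrier}
There are numbers $0<\alpha\le K^Ce^{-\pi ms/(2p)}$ and $0<\theta_0<\pi/2$, and a Lipschitz function $\varphi:[0,\pi/2]\to[0,2]$ that is positive exactly on $[0,\theta_0)$, with the following property. Let $z=|x|^\alpha\varphi(\theta)$, and let $u_j$ be the solution in $B^+$ with conductivity $\sigma_j$ and boundary values $z$. Then $(z-u_j)_+\to0$ in $L^p(B^+)$.
\end{prop}

\begin{rmk}
The two propositions match. Proposition~\ref{prop:slope} allows the slope $ms/p$, and the barrier has essentially this slope, measured on the logarithm of its distance from its maximum. Two opposite extremes of a solution cannot both be farther than $\pi/2$ from the middle level. The product of these two numbers is $\Gamma K^{1/p}$.
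\end{rmk}

\subsection{Tools for Regularity}

The proof of Proposition~\ref{prop:slope} rests on an elementary inequality, proved as Proposition~\ref{prop:pointwise} in the appendix. There is a number $s\le s_1\le(1+C\varepsilon)s$ such that
\begin{equation}\label{eq:pointwise}
\sigma\paren{(p-1-\varepsilon)q^p-p\lambda q^{p-1}}\ge\frac Ks\,\lambda^{p-1}(q-s_1\lambda)
\end{equation}
for all $q,\lambda\ge0$ and $\sigma\in[1,K]$. The right side is linear in $q$ and does not involve $\sigma$.

\begin{proof}[Proof of Proposition~\ref{prop:slope}]
Put $H=k(\cdot-\ell)$ and $q=((\partial_tw)^2+|\nabla_{\SSS}w|^2)^{1/2}=|x||\nabla w|$. Since $f$ is continuous and positive, $w$ is locally bounded and lies in $W^{1,p}_{\mathrm{loc}}$. For $0\le t\le T$, define
\begin{equation*}
G(t)\triangleq\int H(w^t)|\nabla_{\SSS}w^t|\,d\mu,\qquad M(t)\triangleq\int H(w^t)\,d\mu,\qquad\lambda(t)\triangleq\frac{S_\ell(w^t)}{(1+\varepsilon)s_1}.
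\end{equation*}
Then $\lambda\in L^p(0,T)$. We use the radial weight
\begin{equation*}
\phi(t)\triangleq\begin{cases}1&t\le0,\\ \exp\paren{-\int_0^t\lambda}&0\le t\le T,\\(T+1-t)_+\,\phi(T)&t\ge T.\end{cases}
\end{equation*}
Test \eqref{eq:pde} with $\phi^pH(w)f^{1-p}$. In polar coordinates this gives
\begin{equation*}
\iint\sigma\paren{(p-1)H-H'}q^p\phi^p\,e^{mt}\,d\mu\,dt=p\iint\sigma H\phi^{p-1}\phi'\,q^{p-2}\partial_tw\;e^{mt}\,d\mu\,dt.
\end{equation*}
Since $|H'|\le\varepsilon H$ and $|\partial_tw|\le q$, we obtain $\int_{-\infty}^{T+1}Q(t)e^{mt}\,dt\le0$, where
\begin{equation*}
Q(t)\triangleq\int\sigma H(w)\paren{(p-1-\varepsilon)q^p\phi^p-p\,q^{p-1}\phi^{p-1}|\phi'|}d\mu.
\end{equation*}
We bound $Q$ from below in three ranges.
\begin{itemize}
\item[-] For $t<0$ we have $Q\ge0$.
\item[-] For $0<t<T$ we have $|\phi'|=\lambda\phi$ and $G=(1+\varepsilon)s_1\lambda(M+v^2)$. By \eqref{eq:pointwise} and $q\ge|\nabla_{\SSS}w|$,
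\begin{equation*}
Q\ge\frac Ks\,\phi^p\lambda^{p-1}(G-s_1\lambda M)\ge\varepsilon v^2\phi^p\lambda^p=\varepsilon v^2|\phi'|^p.
\end{equation*}
\item[-] For $T<t<T+1$, Young's inequality gives $Q\ge-CK|\phi'|^p=-CK\phi(T)^p$.
\end{itemize}
Together with H\"older's inequality, these bounds yield
\begin{equation*}
\varepsilon v^2\,T^{1-p}(1-\phi(T))^p\le\varepsilon v^2\int_0^T|\phi'|^p\,dt\le CKe^{mT}\phi(T)^p.
\end{equation*}
Thus either $\phi(T)\ge1/2$ or $\phi(T)^{-p}\le K^Ce^{mT}$. In both cases
\begin{equation*}
\int_0^T\lambda(t)\,dt\le\frac{mT}{p}+C\log K.
\end{equation*}
We divide by $T$ and use $(\log K)/T\le\varepsilon$ to finish the proof.
\end{proof}

To apply Lemma~\ref{lem:sym}, we need to know that a small value of a solution is visible, in measure, on most of the surrounding spheres.

\begin{lemma}\label{lem:thick}
Let $f\ge0$ be a solution in $B_{e^{T+2}}$, and suppose that $\inf_{B_{1/2}}f<h$. Then the set of $t\in[0,T]$ with $\mu(f^t<2h)<v$ has measure at most $T/K$.
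\end{lemma}

\begin{proof}
Otherwise this set has measure at least $1/K$ in some interval $[i,i+1]\subset[0,T]$. After a dilation, which preserves the hypothesis on the infimum, we may assume $i=0$. Call this part of the set $\calT$, and let $g=(1-f/2h)_+$. Then $g$ is a subsolution with $0\le g\le1$, and $\mu(g^t>0)<v$ for $t\in\calT$.

Choose $t_1\in[0,1]$ that splits $\calT$ into two parts of equal measure. Let $\phi(t)=1$ for $t\le t_1$, and let $\phi(t)=2|\calT\cap[t,\infty)|/|\calT|$ for $t\ge t_1$. Then $|\phi'|\le2K$, and $\phi'=0$ almost everywhere outside $\calT$. The first bound in \eqref{eq:moser} gives
\begin{equation*}
\int_{B_{e^{t_1}}}|\nabla g|^p\le CK^{p+1}v.
\end{equation*}
The function $g$ vanishes on a subset of $B_{e^{t_1}}$ of measure at least $c/K$. So the Poincar\'e inequality gives $\int_{B_1}g^p\le CK^{p+2}v$. By the second bound in \eqref{eq:moser},
\begin{equation*}
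\sup_{B_{1/2}}g^p\le CK^{n/p+p+2}v\le C/K.
\end{equation*}
Hence $g\le1/2$ on $B_{1/2}$. This means $f\ge h$ there, a contradiction.
\end{proof}

\subsection{Tools for the Construction}

We first describe the averaged response of the layers. We then build a subsolution for the averaged equation and transfer it to the conductivities $\sigma_j$.

Let $e_t$ and $e_\theta$ be the unit vectors in the directions of increasing $t$ and $\theta$. We identify their span with $\RR^2$. In this frame the unit normal to the layers is the constant vector $\nu=(1,s)/\sqrt{1+s^2}$. For $E\in\RR^2$, let $E^+$ and $E^-$ be the unique minimizers of
\begin{equation*}
\tfrac1pK|E^+|^p+\paren{1-\tfrac1p}|E^-|^p\quad\text{subject to}\quad\tfrac1pE^++\paren{1-\tfrac1p}E^-=E,\quad E^+-E^-\in\RR\nu.
\end{equation*}
These are the fields in the two materials. The corresponding fluxes and their mean are
\begin{equation*}
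J^+\triangleq K|E^+|^{p-2}E^+,\qquad J^-\triangleq|E^-|^{p-2}E^-,\qquad J(E)\triangleq\tfrac1pJ^++\paren{1-\tfrac1p}J^-.
\end{equation*}
The first order condition for the minimum is $(J^+-J^-)\cdot\nu=0$.

\begin{lemma}\label{lem:flux}
The map $J$ is continuous, positively homogeneous of degree $p-1$, and strictly monotone. It satisfies $J(E)\cdot E\ge|E|^p$ and $|J(E)|\le K|E|^{p-1}$.
\end{lemma}

\begin{proof}
Continuity and homogeneity follow from uniqueness of the minimizer. The jump of the flux is orthogonal to $\nu$, and the jump of the field is parallel to $\nu$. Hence, for any $E$ and $F$,
\begin{equation*}
J(E)\cdot F=\tfrac1pJ^+(E)\cdot F^++\paren{1-\tfrac1p}J^-(E)\cdot F^-.
\end{equation*}
Strict monotonicity is therefore inherited from the two materials. Taking $F=E$ shows that $J(E)\cdot E$ is the minimum value. This is at least $|E|^p$ by Jensen's inequality, and at most $K|E|^p$ by the choice $E^\pm=E$. H\"older's inequality then gives $|J(E)|\le K^{1/p}(J(E)\cdot E)^{1-1/p}\le K|E|^{p-1}$.
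\end{proof}

Write $J=(X,Y)$ for the radial and angular components. A purely angular field produces a large radial flux. Precisely, Proposition~\ref{prop:ratio} in the appendix shows that $Y(0,-1)<0$ and
\begin{equation}\label{eq:kappa}
\kappa\triangleq\frac{X(0,-1)}{|Y(0,-1)|}=\frac{p-1}{p}\,s+O(1/s).
\end{equation}

\begin{lemma}\label{lem:inverse}
For all $a,y\in\RR$ there is a unique number $\Phi(a,y)$ with $Y(a,\Phi(a,y))=-y$. The function $\Phi$ is continuous, and
\begin{equation}\label{eq:phi1}
|\Phi(a,y)|\le2K|a|+(2|y|)^{1/(p-1)}.
\end{equation}
If $a>0$ and $y\ge0$, then
\begin{align}
\Phi(a,y)&\le2Ka-(y/K)^{1/(p-1)},\label{eq:phi2}\\
X(a,\Phi(a,y))&\ge(\kappa-1)y+\frac{a^{p-1}}{2\kappa}.\label{eq:phi3}
\end{align}
\end{lemma}

\begin{proof}
For $E=(a,b)$, Lemma~\ref{lem:flux} gives
\begin{equation}\label{eq:coercive}
b\,Y(E)\ge|E|^{p-1}(|E|-K|a|).
\end{equation}
So $b\mapsto Y(a,b)$ is a strictly increasing bijection of $\RR$, and $\Phi$ is well defined and continuous. Now take $b=\Phi(a,y)$. By \eqref{eq:coercive}, either $|E|\le2K|a|$ or $|E|^{p-1}\le2|y|$. This proves \eqref{eq:phi1}.

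Let $a>0$ and $y\ge0$. If $|E|>Ka$, then \eqref{eq:coercive} forces $b<0$, so $b\le a-|E|$. Otherwise $b\le|E|\le2Ka-|E|$. Since $y\le K|E|^{p-1}$, both cases give \eqref{eq:phi2}.

By homogeneity, some nonnegative multiple $F$ of $(0,-1)$ has $J(F)=(\kappa y,-y)$. Monotonicity gives
\begin{equation*}
0\le(J(E)-J(F))\cdot(E-F)=(X(E)-\kappa y)\,a,
\end{equation*}
so $X(E)\ge\kappa y\ge y$. It follows that $2X(E)\ge|J(E)|\ge|E|^{p-1}\ge a^{p-1}$. Writing $X=(1-1/\kappa)X+X/\kappa$ proves \eqref{eq:phi3}.
\end{proof}

\begin{lemma}\label{lem:subsolution}
There are $\alpha$, $\theta_0$ and $\varphi$ as in Proposition~\ref{prop:barrier} such that $z=|x|^\alpha\varphi(\theta)$ satisfies $\dv J(\nabla z)\ge0$ in $B^+$ in the sense of distributions.
\end{lemma}

\begin{proof}
Put $C_0=2+(n+1)/(p-1)$, and set
\begin{equation*}
\alpha\triangleq K^{C_0}\exp\paren{-\frac{\pi m\kappa}{2(p-1)}},\qquad\delta\triangleq\frac1\kappa,\qquad\eta\triangleq\frac{m(\alpha/2)^{p-1}}{2\kappa}.
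\end{equation*}
By \eqref{eq:kappa}, $\alpha$ has the required size. In particular $\alpha\le K^{-2}$.

We prescribe the angular flux first. Let
\begin{equation*}
W(\theta)\triangleq e^{-m(\kappa-1)\theta}\sin^{n-2}\theta\qquad\text{and}\qquad y(\theta)\triangleq\frac{\eta}{W(\theta)}\int_0^{\min\{\theta,\delta\}}W.
\end{equation*}
Then $y$ is continuous and nonnegative on $[0,\pi/2]$, with $y(0)=0$, and
\begin{equation}\label{eq:y}
y'+(n-2)\,y\cot\theta=m(\kappa-1)y+\eta\,\mathbf 1_{\{\theta<\delta\}}.
\end{equation}
On $[0,\delta]$ we have $y\le e^m\eta\delta\le C\alpha^{p-1}$. On $[\pi/2-2\delta,\pi/2]$ we have $W\le Ce^{-\pi m\kappa/2}$. Since $\int_0^\delta W\ge c\delta^{n-1}$ and $\kappa\le K$, it follows that
\begin{equation}\label{eq:ylarge}
\delta\,(y/K)^{1/(p-1)}\ge cK^{C_0-1-(n+1)/(p-1)}=cK\quad\text{on }[\pi/2-2\delta,\pi/2].
\end{equation}

Now let $\varphi$ solve
\begin{equation*}
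\varphi'=\Phi(\alpha\varphi,y(\theta)),\qquad\varphi(0)=1.
\end{equation*}
A $C^1$ solution exists on $[0,\pi/2]$ by Peano's theorem and \eqref{eq:phi1}. On $[0,\delta]$ we have $|\varphi'|\le2K\alpha|\varphi|+C\alpha$, so $\varphi\ge1/2$ there. As long as $\varphi>0$, inequality \eqref{eq:phi2} gives
\begin{equation*}
\varphi'\le2K\alpha\varphi-(y/K)^{1/(p-1)},
\end{equation*}
and in particular $\varphi\le2$. By \eqref{eq:ylarge}, $\varphi$ cannot stay positive on all of $[0,\pi/2-\delta]$. Let $\theta_0$ be its first zero, and redefine $\varphi$ to be zero after $\theta_0$.

For $0<\theta<\theta_0$ we have $\nabla z=|x|^{\alpha-1}(\alpha\varphi,\varphi')$. Therefore $J(\nabla z)=|x|^{(\alpha-1)(p-1)}(X,-y)$, where $X=X(\alpha\varphi,\varphi')$. By \eqref{eq:phi3} and \eqref{eq:y},
\begin{align*}
|x|^{p-\alpha(p-1)}\dv J(\nabla z)&=(m+(p-1)\alpha)X-y'-(n-2)\,y\cot\theta\\
&\ge\frac{m(\alpha\varphi)^{p-1}}{2\kappa}-\eta\,\mathbf 1_{\{\theta<\delta\}}\ge0.
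\end{align*}
Across the cone $\theta=\theta_0$ the angular flux jumps upward, from a nonpositive value to zero. This adds a nonnegative measure to the divergence. The axis adds nothing, since the angular flux tends to zero there.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:barrier}]
Take $z$ from Lemma~\ref{lem:subsolution}. It lies in $W^{1,p}(B^+)$ because $p<n$. Put $p'=p/(p-1)$, and evaluate $E^\pm$, $J^\pm$ and $J$ at $\nabla z(x)$. Let $\chi$ be the $1$-periodic function equal to $1-1/p$ on $[0,1/p)$ and to $-1/p$ on $[1/p,1)$. It has mean zero, so it has a bounded primitive $R$. Define
\begin{equation*}
E_j\triangleq\nabla z+\chi(j\xi)(E^+-E^-).
\end{equation*}
This field equals $E^+$ where $\sigma_j=K$ and $E^-$ where $\sigma_j=1$. Consequently,
\begin{equation*}
J_j\triangleq\sigma_j|E_j|^{p-2}E_j=J+\chi(j\xi)(J^+-J^-).
\end{equation*}

We claim that $E_j$ is nearly a gradient and that $J_j-J$ is nearly divergence free. Off the axis, $\xi$ is smooth in $B^+$ and $\nabla\xi\neq0$. Given $\zeta>0$, we may therefore choose a smooth function $g$ and a smooth vector field $F$, both compactly supported in $B^+$ away from the axis, such that
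\begin{equation*}
\norm{E^+-E^--g\nabla\xi}_{p}\le\zeta,\qquad\norm{J^+-J^--F}_{p'}\le\zeta,\qquad F\cdot\nabla\xi=0.
\end{equation*}
The functions $z_j=z+gR(j\xi)/j$ converge uniformly to $z$, and $\limsup_j\norm{\nabla z_j-E_j}_p\le\zeta$. Also $\dv(\chi(j\xi)F)=\chi(j\xi)\dv F$. This tends to zero weakly in $L^{p'}$, and hence strongly in $W^{-1,p'}$. Letting $\zeta\to0$ slowly with $j$, we obtain $z_j\in z+W_0^{1,p}(B^+)$ such that
\begin{equation*}
z_j\to z\text{ uniformly},\qquad\norm{\nabla z_j-E_j}_p\to0,\qquad\dv(J_j-J)\to0\text{ in }W^{-1,p'}.
\end{equation*}

The map $E\mapsto|E|^{p-2}E$ is uniformly continuous from bounded subsets of $L^p$ to $L^{p'}$. Together with $\dv J\ge0$, this gives
\begin{equation*}
\int\sigma_j|\nabla z_j|^{p-2}\nabla z_j\cdot\nabla\psi\le o(1)\norm{\nabla\psi}_p\quad\text{uniformly for }0\le\psi\in W_0^{1,p}(B^+).
\end{equation*}
The sequences $z_j$ and $u_j$ are bounded in $W^{1,p}$. We take $\psi=(z_j-u_j)_+$ and subtract the equation for $u_j$. The standard monotonicity inequality for $E\mapsto|E|^{p-2}E$ gives
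\begin{equation*}
\int_{\{z_j>u_j\}}(|\nabla z_j|+|\nabla u_j|)^{p-2}|\nabla z_j-\nabla u_j|^2\to0.
\end{equation*}
This implies $\norm{\nabla(z_j-u_j)_+}_p\to0$, directly if $p\ge2$ and by H\"older's inequality if $p<2$. The Poincar\'e inequality completes the proof.
\end{proof}

\begin{rmk}\label{rmk:matrix}
For $p=2$, the proofs of Lemmas~\ref{lem:inverse} and~\ref{lem:subsolution} also apply to $J(E)=AE$, where $A=\nu\otimes\nu+K(I-\nu\otimes\nu)$ and $\nu$ is parallel to $(1,\sqrt K)$. Here $\kappa=(K-1)/(2\sqrt K)$, which is asymptotically twice the value in \eqref{eq:kappa}. The solution with boundary values $z$ lies above $z$, so its exponent is at most $K^Ce^{-\pi(n-2)\sqrt K/4}$. Thus the first half of Theorem~\ref{thm:main} fails for matrices with eigenvalues in $[1,K]$.
\end{rmk}

\section{Proof of the Main Theorem}

We begin with regularity, which follows by playing Proposition~\ref{prop:slope} against Lemma~\ref{lem:sym}.

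\begin{theorem}\label{thm:regularity}
Let $A=\Gamma K^{1/p}+C_1K^{1/(2p)}\log K$, where $C_1=C_1(n,p)$ is large enough. Then every solution in $B_{e^{T+2}}$ with $0\le u\le1$ satisfies $\osc_{B_{1/2}}u\le1-e^{-A}$.
\end{theorem}

\begin{proof}
Suppose not. Then $f_1=u$ and $f_2=1-u$ both have infimum less than $e^{-A}$ on $B_{1/2}$. They are nonconstant, so they are positive by Harnack's inequality. Put $w_i=\log f_i$. We consider the interval of levels $[1-A,-1]$, whose length is $L=A-2\le K$.

By Lemma~\ref{lem:thick}, there is a set of $t\in[0,T]$ of measure at least $(1-2/K)T$ on which
\begin{equation*}
w_i^t\in W^{1,1}(\SSS)\quad\text{and}\quad\mu(w_i^t\le1-A)\ge v\qquad\text{for }i=1,2.
\end{equation*}
Fix such a $t$. The sets $\{w_1^t\le-1\}$ and $\{w_2^t\le-1\}$ are disjoint, because $f_1+f_2=1$. Each of them therefore has measure at most $1-v$. Moreover, the radii $\theta_i=\theta_{w_i^t}(-1)$ satisfy $\theta_1+\theta_2\le\pi$, since $U(\theta)+U(\pi-\theta)=1$.

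Let $D_0=C\varepsilon^{-1}\log^2K$ be the error term in Lemma~\ref{lem:sym}, and note that $L>D_0$. We apply that lemma to both functions and use $1/a+1/b\ge4/(a+b)$ to get
\begin{equation*}
\int_{1-A}^{-1}\paren{S_\ell(w_1^t)+S_\ell(w_2^t)}d\ell\ge\frac{4L(L-D_0)}{\pi+2/K}.
\end{equation*}
For the remaining $t$ the left side is nonnegative. Averaging over $t\in[0,T]$ and applying Proposition~\ref{prop:slope} at each level, we find
\begin{equation*}
\paren{1-\frac2K}\frac{4L(L-D_0)}{\pi+2/K}\le2L(1+C\varepsilon)\frac{ms}p.
\end{equation*}
Hence
\begin{equation*}
A-2=L\le(1+C\varepsilon)\frac{\pi ms}{2p}+D_0\le\Gamma K^{1/p}+CK^{1/(2p)}\log K,
\end{equation*}
where $C$ does not depend on $C_1$. This is a contradiction once $C_1$ is large enough.
\end{proof}

Next we use Proposition~\ref{prop:barrier} to build the irregular solution.

\begin{theorem}\label{thm:example}
Let $\alpha$ be as in Proposition~\ref{prop:barrier}. For some $j$, the conductivity $\sigma_j$ has a bounded nonzero solution $u$ in $B_1$ that is odd in $x_n$ and satisfies
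\begin{equation*}
|u(x/e)|\ge e^{-2\alpha}|u(x)|\quad\text{for all }x\in B_1.
\end{equation*}
\end{theorem}

\begin{proof}
The solutions $u_j$ of Proposition~\ref{prop:barrier} take values in $[0,2]$. By the interior H\"older estimates, a subsequence converges locally uniformly in $B^+$ to a function $u_\infty$. The proposition gives $u_\infty\ge z$. Harnack's inequality passes to the limit, so $u_\infty>0$ throughout $B^+$. Hence $u_\infty>e^{-\alpha}z$ at every point of $B^+$, whether or not $z$ vanishes there.

The set $\Sigma=\{|x|=1/e,\ x_n>0,\ \theta\le\theta_0\}$ is a compact subset of $B^+$. So we can fix $j$ with $u_j\ge e^{-\alpha}z$ on $\Sigma$. The same inequality holds on the rest of the hemisphere of radius $1/e$, where $z=0$. Therefore
\begin{equation*}
u_j(x/e)\ge e^{-\alpha}z(x/e)=e^{-2\alpha}z(x)\quad\text{when }|x|=1\text{ and }x_n>0.
\end{equation*}
The second part of Lemma~\ref{lem:reduction}, with $\gamma=2\alpha$, gives the result.
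\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:regularity} and the first part of Lemma~\ref{lem:reduction} give the oscillation estimate with exponent $e^{-A}/(T+3)$. This is at least $\alpha_-$ when $C$ is large.

The solution in Theorem~\ref{thm:example} has $u(0)=0$. At any point with $u(x)\ne0$, it satisfies $|u(e^{-i}x)|\ge e^{-2\alpha i}|u(x)|$ for all $i\geq 0$. So it is not H\"older at the origin with any exponent larger than $2\alpha$, and $2\alpha<\alpha_+$ when $C$ is large.
\end{proof}

\section{Entire Solutions}\label{sec:entire}

The estimate in Theorem~\ref{thm:main} is invariant under dilations, and the conductivity in the example is invariant under dilation by $e$. We can therefore read both statements at infinity.

\begin{theorem}[Liouville Theorem]\label{thm:entire}
Let $K$ and $\alpha_\pm$ be as in Theorem~\ref{thm:main}.
\begin{itemize}
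\item[-] Every solution in $\RR^n$ with $u(x)=o(|x|^{\alpha_-})$ as $|x|\to\infty$ is constant.
\item[-] Some conductivity taking only the values $1$ and $K$ has a nonconstant solution in $\RR^n$ with $u(x)=o(|x|^{\alpha_+})$.
\end{itemize}
\end{theorem}

\begin{proof}
For the first statement, let $R\to\infty$ in Theorem~\ref{thm:main}.

For the second, take $\sigma_j$ and $u$ from Theorem~\ref{thm:example}, and let $N_i$ be the supremum of $|u|$ on $B_{e^{-i}}$. Then $N_{i+1}\ge e^{-2\alpha}N_i$. The functions $h_i(x)=u(e^{-i}x)/N_i$ solve the equation with conductivity $\sigma_j$ in $B_{e^i}$. They satisfy
\begin{equation*}
h_i(0)=0,\qquad\sup_{B_1}|h_i|=1,\qquad\sup_{B_{e^l}}|h_i|\le e^{2\alpha l}\quad\text{for }l=0,\dots,i.
\end{equation*}
A subsequence converges locally uniformly to an entire solution with the same three properties, now for all $l\geq 0$. This solution is nonconstant and grows at most like $|x|^{2\alpha}$.
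\end{proof}

\appendix
\section{Appendix}

\begin{prop}\label{prop:pointwise}
Inequality \eqref{eq:pointwise} holds with $s_1=(1+C\varepsilon)s$.
\end{prop}

\begin{proof}
The case $\lambda=0$ is trivial, so by homogeneity we may take $\lambda=1$. The inequality is linear in $\sigma$, so it is enough to treat the two endpoints. Note that $\varepsilon\ge K^{-1/p}$, and thus $1/s\le C\varepsilon$.

For $\sigma=K$ we need
\begin{equation*}
(p-1-\varepsilon)q^p-pq^{p-1}-q/s\ge-1-C\varepsilon.
\end{equation*}
The left side is nonnegative once $q$ exceeds a constant depending on $p$. For smaller $q$, the claim follows from $(p-1)q^p-pq^{p-1}\ge-1$.

For $\sigma=1$, Young's inequality gives $pq^{p-1}\le\varepsilon q^p+C\varepsilon^{1-p}\le\varepsilon q^p+C\varepsilon K$. For $a>0$, a direct computation with the definition of $s$ shows that
\begin{equation*}
\min_{q\ge0}\paren{aq^p-\frac Ksq}=-K\paren{\frac{p-1}a}^{1/(p-1)}.
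\end{equation*}
With $a=p-1-2\varepsilon$, we obtain $(p-1-\varepsilon)q^p-pq^{p-1}\ge Kq/s-K(1+C\varepsilon)$, as required.
\end{proof}

\begin{prop}\label{prop:ratio}
We have $Y(0,-1)<0$, and \eqref{eq:kappa} holds.
\end{prop}

\begin{proof}
Write $\nu=(\sin\beta,\cos\beta)$, where $\tan\beta=1/s$, and put $\tau=(\cos\beta,-\sin\beta)$. Let $p'=p/(p-1)$. Below, $a\simeq b$ means $a=b\,(1+O(s^{-2}))$. The definition of $s$ gives
\begin{equation}\label{eq:Ks}
Ks^{-p}/p=(p-1)(p')^{p-1}.
\end{equation}

For $E=(0,-1)=\tau\sin\beta-\nu\cos\beta$, the two fields have the form $E^\pm=\tau\sin\beta-b_\pm\nu$, where
\begin{equation*}
\frac{b_+}p+\frac{b_-}{p'}=\cos\beta\qquad\text{and}\qquad K|E^+|^{p-2}b_+=|E^-|^{p-2}b_-\triangleq N.
\end{equation*}
The numbers $b_\pm$ have the same sign, so both are positive. Hence $b_-\le p'$ and $N\le|E^-|^{p-1}\le C$.

The quantity $K|E^+|^{p-2}b_+$ increases with $b_+$. At $b_+=\sin\beta$ it is of order $Ks^{1-p}$, which is of order $s$ by \eqref{eq:Ks}. So $b_+\le\sin\beta$. Then $|E^+|$ is of order $1/s$, and $b_+=N|E^+|^{2-p}/K=O(s^{-2})$. It follows that
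\begin{equation*}
|E^+|\simeq1/s,\qquad b_-\simeq p',\qquad N\simeq(p')^{p-1}.
\end{equation*}
The mean flux is $J=P\tau-N\nu$, where
\begin{equation*}
P=\paren{\frac Kp|E^+|^{p-2}+\frac1{p'}|E^-|^{p-2}}\sin\beta\simeq\frac{Ks^{1-p}}p\simeq(p-1)Ns
\end{equation*}
by \eqref{eq:Ks}. Therefore
\begin{equation*}
X=P\cos\beta-N\sin\beta\simeq(p-1)Ns\qquad\text{and}\qquad-Y=P\sin\beta+N\cos\beta\simeq pN.
\end{equation*}
Taking the ratio proves \eqref{eq:kappa}.
\end{proof}

\end{document}
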